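# The spectrum of the transfer matrices on the irreducible modules of the Yangian $Y(\mathfrak{gl}_n)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the joint spectrum, with multiplicities, of the twisted XXX transfer matrices on every irreducible finite-dimensional module of $Y(\mathfrak{gl}_n)$. The eigenvalues are parameterized by points of Mirković–Vilonen cycles. We deduce that the spectrum on an irreducible module can be degenerate for all twists, which disproves the conjecture that XXX spin chains are perfectly integrable.

## 1. Introduction

The transfer matrices of the XXX spin chain with a twist $c=(c_1,\dots,c_n)$ generate a commutative subalgebra of $Y(\mathfrak{gl}_n)$, the Bethe algebra. Nazarov and Olshanski [NO] showed that it is maximal commutative when the $c_i$ are distinct.

Its spectrum is known on several classes of modules. For tensor products of vector representations, Mukhin, Tarasov and Varchenko [MTV2] identified it with a fiber of the discrete Wronski map; see also [CLV]. Products of evaluation modules in generic position were treated in [RV], and tame modules in [IMR]. For arbitrary modules, Baxter's relations [MTV2, FH] give the form of an eigenvalue. They do not say which solutions of the Bethe equations occur in a given irreducible module, or how often.

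Lu [Lu] conjectured that spin chains are *perfectly integrable*: on an irreducible module the Bethe algebra should have a cyclic vector and act through a Frobenius algebra. Every joint eigenspace would then be a line. This is true for Gaudin models [FFR, Lu].

One step of our argument, the count in Proposition 4, parallels the method with which Takemura [T] decomposed the level-1 modules of $U_q(\widehat{\mathfrak{sl}}_n)$ under a level-0 action. He starts at a generic parameter, where his commuting operators are triangular with simple spectrum, specializes, and passes to the quotient by symmetric polynomials. He obtains a one-sided bound, and a count shows that it is exact. A spin chain is a quotient of the same kind, and our parameters are its evaluation points. In [T] the eigenfunctions survive the specialization. Ours collide, and we count the collisions by the fusion of Mirković–Vilonen (MV) cycles [BKK].

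The outcome is a formula for the spectrum on any irreducible module, in every weight and for every twist with distinct non-zero entries (Theorem 5). It expresses the multiplicities through intersection numbers and the coordinates of the module in the MV basis. We then show that these coordinates are unbounded. For $n\ge12$ there are irreducible modules whose spectrum is never simple, and for suitable $n$ the joint eigenspaces have arbitrarily large dimension (Theorem 10). We do not determine the smallest such $n$.

## 2. The transfer matrices of the Yangian $Y(\mathfrak{gl}_n)$

### 2.1. Definition of the transfer matrices

We follow the book [M].

**Definition 1.** The Yangian $Y(\mathfrak{gl}_n)$ is generated by the coefficients of the series $t_{ij}(z)=\delta_{ij}+\sum_{k\ge1}t_{ij}^{(k)}z^{-k}$, with the relations
$$(z-w)[t_{ij}(z),t_{kl}(w)]=t_{kj}(z)t_{il}(w)-t_{kj}(w)t_{il}(z)$$
and the coproduct $t_{ij}\mapsto\sum_kt_{ik}\otimes t_{kj}$.

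All modules are finite-dimensional. Their Grothendieck ring is commutative. The Hopf subalgebra $Y(\mathfrak{sl}_n)$ consists of the elements unchanged when all $t_{ij}(z)$ are multiplied by a scalar series. It is generated by $\mathfrak{sl}_n$ and a second copy of the adjoint representation [D1].

A $\mathfrak{gl}_n$-module gives the evaluation module $t_{ij}(z)\mapsto\delta_{ij}+E_{ij}/(z-a)$. We write $S^N(a)$ for the $N$-th symmetric power of $\mathbb C^n$ at the point $a$, and $V(a)=S^1(a)$. The shift of a module $M$ by $z\mapsto z-\varepsilon$ is denoted $M(\varepsilon)$.

Let $t^I_J(z)$ be the quantum minors, with arguments $z,z-1,\dots,z-|I|+1$. Throughout, $c_1,\dots,c_n$ are distinct and non-zero. Put
$$T_k(z)=\sum_{|I|=k}t^I_I(z)\prod_{i\in I}c_i,\qquad \tau(u,z)=\frac{\sum_{k=0}^n(-1)^kT_k(z)u^{n-k}}{\prod_i(u-c_i)} .\tag{2.1}$$
The coefficients of the $T_k$ generate the Bethe algebra. They preserve each weight space $M_\nu$, and there
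$$\tau(u,z)=1-z^{-1}\sum_i\frac{\nu_ic_i}{u-c_i}+O(z^{-2}).\tag{2.2}$$
We use the letters $T_k$ and $\tau$ for the eigenvalues as well.

**Definition 2.** $\mathrm{Sp}_\nu(M)$ is the formal sum of the joint eigenvalues $\tau$ on $M_\nu$, each counted with the dimension of its generalized eigenspace.

This sum is additive on the Grothendieck group. It is continuous in $c$ and in the evaluation points.

### 2.2. Products of vector representations

In [MTV2] the Yangian acts on a space of $(\mathbb C^n)^{\otimes N}$-valued polynomials, commuting with the symmetric polynomials. The quotients by maximal ideals of symmetric polynomials are the modules $V(z_1)\otimes\dots\otimes V(z_N)$, with the factors suitably ordered. The order does not affect the spectrum. We need one consequence of that paper.

**Proposition 1** ([MTV2]). *For every joint eigenvalue on $V(z_1)\otimes\dots\otimes V(z_N)$ and every $i$, there is a polynomial $Q_i\ne0$ such that*
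$$\sum_{k=0}^n(-1)^kc_i^{-k}\,T_k(z)\,Q_i(z-k)=0.\tag{2.3}$$

### 2.3. Products of symmetric powers

Consider
$$M=\bigotimes_{a=1}^mS^{N_a}(\sigma_a+N_a),\qquad \chi_0=\prod_a(z-\sigma_a),\qquad\chi_\infty=\prod_a(z-\sigma_a-N_a).\tag{2.4}$$
Since $S^N(\sigma+N)$ is a subquotient of $V(\sigma+1)\otimes\dots\otimes V(\sigma+N)$, Proposition 1 applies to $M$.

**Lemma 1.** *On $M$ each $\chi_\infty T_k$ is a polynomial of degree at most $m$, and $\tau(0,z)=\chi_0/\chi_\infty$. If the $\sigma_a$ are pairwise incongruent modulo $\mathbb Z$, the spectrum is simple for generic $c$.*

*Proof.* The minor $t^I_I$ is the quantum determinant of $Y(\mathfrak{gl}_{|I|})$, so it acts on $S^N(a)$ as $1+\sum_{i\in I}E_{ii}/(z-a)$. The other minors are obtained by commutators with $\mathfrak{gl}_n$, so they too have only a simple pole at $a$. The first two claims follow from the coproduct $t^I_J\mapsto\sum_{I'}t^I_{I'}\otimes t^{I'}_J$.

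As all $c_{k+1}/c_k\to0$, the operator $T_k/(c_1\cdots c_k)$ tends to $t^{1\dots k}_{1\dots k}$. By the same coproduct formula these minors are triangular on tensor products of monomials, ordered lexicographically by weight. The diagonal entries are
$$\prod_a\Bigl(1+\frac{l_{ak}}{z-\sigma_a-N_a}\Bigr),$$
where $l_{ak}$ is the degree of the $a$-th monomial in the first $k$ variables. For incongruent $\sigma_a$ they determine all the $l_{ak}$. ∎

## 3. Mirković–Vilonen cycles and the representations of $Y(\mathfrak{gl}_n)$

### 3.1. Lattices

Fix an integer $K$, unrelated to $n$. Let $O=\mathbb C[t]$, and let $v_1,\dots,v_K$ be the standard basis of the space of rows $\mathbb C(t)^K$. A *lattice* is a finitely generated $O$-submodule $L\supset O^K$. Its support is the spectrum of $t$ on $L/O^K$.

A variety of lattices supported at $0$ can be *placed at* $\varepsilon$ by substituting $t-\varepsilon$ for $t$. Taking sums of lattices, we regard a product of such varieties, placed at distinct points, as a variety of lattices.

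The map $g\mapsto O^Kg^{-1}$ identifies the affine Grassmannian of $GL_K$ with the set of finitely generated submodules that agree with $O^K$ away from $0$. Filter such a module by the subspaces $\langle v_j:j\ge i\rangle$, and separately by $\langle v_j:j\le i\rangle$. The graded pieces are $t^{-\mu_i}O$ and $t^{-\eta_i}O$ respectively. We call $\mu$ the *top* and $\eta$ the *bottom*.

An *MV cycle* is the closure of an irreducible component of the locus with given top and bottom. Its dimension is $\sum_ii(\eta_i-\mu_i)$. For example, the lattices $O^K+t^{-1}\ell$, where $\ell$ is a line in $\langle v_i,\dots,v_j\rangle$, form an MV cycle $P_{ij}\cong\mathbb P^{j-i}$.

Place two MV cycles $Z_1,Z_2$ at $0$ and at $\varepsilon\neq0$, and take the closure of the resulting family over the $\varepsilon$-line. The divisor $\varepsilon=0$, with its multiplicities, is the *fusion* $Z_1*Z_2$.

### 3.2. The two bases

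Let $U\subset GL_K$ be the upper unitriangular group, with entries $g_{ij}$ of degree $j-i$ and $g_{ii}=1$. Let $e_i$ be its Chevalley generators and $\alpha_i$ the simple roots. For a word $\mathbf i=(i_1,\dots,i_N)$, let $\langle\mathbf i,f\rangle$ be the coefficient of $s_1\cdots s_N$ in $f(e^{s_1e_{i_1}}\cdots e^{s_Ne_{i_N}})$.

**Proposition 2** ([BKK], in particular Theorems 1.3 and 1.4). *The algebra $\mathbb C[U]$ has a basis $\{b_Z\}$ of weight vectors, indexed by the MV cycles up to translation by the matrices $t^\lambda$, with the following properties.*

a) *Schubert varieties in ordinary Grassmannians give the corresponding flag minors. In particular $b_{P_{ij}}=g_{ij}$.*

b) *The components of $Z_1*Z_2=\sum m_ZZ$ are MV cycles whose top is the sum of the two tops, and $b_{Z_1}b_{Z_2}=\sum m_Zb_Z$.*

c) *We have $\langle\mathbf i,b_Z\rangle\ge0$. If this number is positive and $Z$ has top $\mu$, then every $\mu-\alpha_{i_1}-\dots-\alpha_{i_k}$ lies in the convex hull of the $\lambda$ such that $\bigoplus_i t^{-\lambda_i}Ov_i\in Z$.*

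Part c) is the equality of measures in their Theorem 1.4, read on the supports.

The second basis is the dual canonical basis at $q=1$ [Lus]. Its elements $b$ are polynomials in the $g_{ij}$ with integer coefficients, and $\langle\mathbf i,b\rangle\ge0$. Its structure constants are non-negative integers.

Both bases are *biperfect* [BKK, §2]. We use two consequences, in which the $e_i$ act by left or right derivations.

- Each basis contains a basis of every joint kernel of such derivations. It also contains a basis of every irreducible $\mathfrak{sl}_K$-module $V_\lambda\subset\mathbb C[U]$, realized as a span of products of flag minors.
- If $k$ is maximal with $e_i^kb\ne0$, then $e_i^kb/k!$ is in the basis. For fixed $k$ it determines $b$.

**Lemma 2.** *The two bases agree on $V_\lambda$ when $\lambda$ is a sum of two fundamental weights.*

*Proof.* We use induction on the degree. Let $b$ be an element of positive degree in one basis. Choose $i$ with $e_ib\ne0$, and put $b'=e_i^kb/k!$ with $k$ maximal. The vector $b'$ lies in both the kernel and the image of $e_i$, so its $\mathfrak{sl}_2$-weight is positive. All $\mathfrak{sl}_2$-weights of $V_\lambda$ are at most $2$. Hence $e_i^{k+1}$ kills the weight space of $b$.

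In either basis, therefore, $e_i^k/k!$ sends the elements of this weight to $0$ or to distinct basis elements. The coordinate function of $b$ is that of $b'$ composed with $e_i^k/k!$. By induction it is a coordinate function for the other basis too. ∎

This lemma is also contained in the recent preprint [CB].

### 3.3. The modules associated with the dual canonical basis

The next statement combines Drinfeld's functor with the description of the simple modules of affine Hecke algebras.

**Proposition 3** ([D2, A, LNT]). *Consider the homomorphism $g_{ij}\mapsto[S^{j-i}(j)]$ from $\mathbb C[U]$ to the complexified Grothendieck ring of $Y(\mathfrak{gl}_n)$.*

a) *It sends each dual canonical element $b$ to the class of a module $M(b)$ which is irreducible or zero.*

b) *For $k\le n$, the minor with rows $1,\dots,k$ and columns $l+1,\dots,l+k$ gives an evaluation module of highest weight $(l^k)$.*

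c) *Up to multiplying the $t_{ij}(z)$ by a scalar series, every irreducible module is, for some $K$, of the form*
$$M(b^1)(\varepsilon_1)\otimes\dots\otimes M(b^s)(\varepsilon_s),\tag{3.1}$$
*with the $\varepsilon_p$ pairwise incongruent modulo $\mathbb Z$.*

A scalar series only rescales the $T_k$, so it is enough to treat the modules (3.1).

Call $\mu\ne0$ *adapted* to $f$ if $f$ is a combination of monomials $\prod_ag_{i_aj_a}$, $i_a\le j_a$, in which each $i$ occurs exactly $\mu_i$ times as a first index. Since $g_{ii}=1$, every $\mu$ with large entries is adapted. When we expand $f$ in the MV basis, we fix an adapted $\mu$ and take all the cycles with top $\mu$. They are components of iterated fusions of the $P_{ij}$, so they consist of lattices.

## 4. Wronskians and the spectrum

### 4.1. The differential operator of a lattice

Let $Z=Z_1\times\dots\times Z_s$ be a product of MV cycles consisting of lattices. Let their tops be $\mu^1,\dots,\mu^s$, and place them at pairwise incongruent points $\varepsilon_1,\dots,\varepsilon_s$. Put $N=\dim Z$ and
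$$\chi_0(z)=\prod_{p,i}(z-i-\varepsilon_p)^{\mu^p_i}.$$
Let $m$ be the degree of $\chi_0$ and $\kappa$ the sum of its roots.

For $L\in Z$ consider the map
$$\sum_if_i(t)v_i\longmapsto\sum_{i,p}\operatorname{Res}_{t=\varepsilon_p}f_i(t)\,e^{(i+t)x}\,dt.\tag{4.1}$$
It takes $(t-\varepsilon_p)^{-k-1}v_i$ to $x^ke^{(i+\varepsilon_p)x}/k!$. It therefore identifies $L/O^K$ with an $m$-dimensional space $H_L$ of entire functions, and $H_L$ determines $L$.

Put $u=e^x$ and $\partial=d/dx$. For a basis $h_1,\dots,h_m$ of $H_L$ set
$$\psi_L(u,z)=e^{-zx}\,\frac{\mathrm{Wr}(h_1,\dots,h_m,e^{zx})}{\mathrm{Wr}(h_1,\dots,h_m)}.$$
Then $\psi_L(u,\partial)$, with $\partial$ written on the right, is the monic differential operator with kernel $H_L$.

**Lemma 3.** *Every $m\times m$ minor of the matrix $(\partial^kh_l)$ is $e^{\kappa x}$ times a polynomial in $u$ of degree at most $N$. The polynomial $w_L$ obtained from the Wronskian defines a finite map $w:Z\to\mathbb P^N$. If the components of $L$ have tops $\mu^p$, then $\psi_L(0,z)=\chi_0(z)$.*

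*Proof.* The shift $x\mapsto x+2\pi\sqrt{-1}$ acts on $L/O^K$ as $e^{2\pi\sqrt{-1}\,t}$. So a minor divided by $e^{\kappa x}$ is periodic. It is a polynomial in $x$ and $u^{\pm1}$, hence in $u^{\pm1}$ alone.

If the tops are $\mu^p$, then $H_L$ has a basis whose lowest terms in $u$ are the $x^ke^{(i+\varepsilon_p)x}$ with $k<\mu_i^p$. These terms form a basis of $\ker\chi_0(\partial)$. This excludes negative powers of $u$ and proves the last claim. For generic $L$ the bottoms bound the degree by $N$ in the same way. Both bounds extend to all of $Z$ by continuity.

The coefficients of $w_L$ are linear in the Plücker coordinates of $L/O^K$, and a Wronskian of independent functions is not zero. Thus $w$ is given by sections of an ample bundle without common zeros, and it is finite. ∎

Let $\nu\in\mathbb Z_{\ge0}^n$ have sum $N$.

**Definition 3.** A lattice $L\in Z$ is a *$\nu$-point* if, for each $i$, some non-zero function in $H_L$ vanishes to order at least $m-1+\nu_i$ at $x=\log c_i$.

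At a $\nu$-point the Wronskian vanishes to order at least $\nu_i$ at $\log c_i$. Hence $w_L$ is proportional to $\prod_i(u-c_i)^{\nu_i}$, and there are finitely many $\nu$-points. It also follows that the orders of vanishing in $H_L$ are exactly $0,\dots,m-2,m-1+\nu_i$. So the functions in the definition are unique up to scalars.

Let $\mathcal H$ be the vector bundle on $Z$ with fibers $H_L$. On the $n$-fold fiber product of $\mathbb P(\mathcal H)$ over $Z$, the jets at the points $\log c_i$ define a section of $\bigoplus_i\mathcal O_i(1)^{\oplus(m-1+\nu_i)}$. The rank of this bundle equals the dimension of the fiber product, and the zeros of the section correspond to the $\nu$-points. Let $\iota_Z(L)\ge1$ be the multiplicity of the zero. Define
$$\tau_L(u,z)=\frac{\psi_L(u,z)}{\psi_L(\infty,z)},\qquad\mathrm{Sp}_\nu(Z)=\sum_{\nu\text{-points }L}\iota_Z(L)\,[\tau_L].\tag{4.2}$$

**Lemma 4.** *$\mathrm{Sp}_\nu(Z)$ is continuous in $c$. If $Z_1*Z_2=\sum m_{Z'}Z'$, then*
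$$\lim_{\varepsilon_2\to\varepsilon_1}\mathrm{Sp}_\nu(Z_1\times Z_2\times Z_3\times\cdots)=\sum m_{Z'}\,\mathrm{Sp}_\nu(Z'\times Z_3\times\cdots).$$

*Proof.* Take the fusion family over a small disc, multiplied by the remaining factors. The map (4.1) is a contour integral, so the section above is holomorphic on this family and in $c$. The family is proper, and the section has finitely many zeros in every fiber. By conservation of number [F, Ch. 10], its cycle of zeros varies continuously when the special fiber is counted with the multiplicities $m_{Z'}$. Finally, $\tau_L$ is continuous on the set of zeros, by Lemma 3 and because $w_L$ has degree exactly $N$ there. ∎

### 4.2. The spectrum

We begin with generic evaluation points. The passage from (2.3) to a differential operator is the bispectral duality of [MTV1].

**Proposition 4.** *Let $Z=\prod_{a=1}^mP_{i_aj_a}$ be placed at pairwise incongruent points $\varepsilon_a$. Let $M$ be the module (2.4) with $\sigma_a=i_a+\varepsilon_a$ and $N_a=j_a-i_a$. Then $\mathrm{Sp}_\nu(M)=\mathrm{Sp}_\nu(Z)$.*

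*Proof.* The spaces $H_L$, $L\in Z$, are those spanned by functions $u^{\sigma_a}P_a(u)$, where $P_a\ne0$ is a polynomial of degree at most $N_a$.

We first show that each eigenvalue $\tau$ on $M_\nu$ equals $\tau_L$ for a $\nu$-point $L$. By Lemma 1 we can form the operator of order $m$
$$D=\sum_k(-1)^ku^{n-k}\,(\chi_\infty T_k)(\partial).$$
Its leading coefficient is $\prod_i(u-c_i)$.

Put $\xi=x-\log c_i$. By (2.2), $D$ is a unit times $\xi\partial^m-\nu_i\partial^{m-1}+\cdots$, where the omitted terms lower the order in $\xi$ by at most $m-2$. Thus for $k\ge0$
$$D\xi^{k+m-1}=a_k(k-\nu_i)\xi^k+O(\xi^{k+1}),\qquad a_k\ne0.\tag{4.3}$$
So $D$ maps $\xi^{m+\nu_i}\mathbb C[[\xi]]$ bijectively onto $\xi^{\nu_i+1}\mathbb C[[\xi]]$, and its index on $\mathbb C[[\xi]]$ is $m-1$.

By (2.3), the non-zero functional $h\mapsto(Q_i(\partial-n)h)(\log c_i)$ kills $De^{zx}$ for all $z$. The exponentials span all finite jets, so the functional kills the image of $D$. Hence $D$ has $m$ independent power series solutions. They converge because the singularity is regular. By (4.3), one of them has order $m-1+\nu_i$.

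In the variable $u$ the equation is Fuchsian. Its solutions behave as $u^{\sigma_a}$ at $0$ and as $u^{\sigma_a+N_a}$ at $\infty$, and we have shown that they have no other singularities. Since the $\sigma_a$ are incongruent, $\ker D=H_L$ for a $\nu$-point $L\in Z$. Then $\psi_L=\chi_\infty\tau$, and so $\tau_L=\tau$.

We now count. Let $H_a$ be the hyperplane classes of the factors of $Z$. The bundle $\mathcal H$ is the sum of the tautological line bundles, so its Segre classes are the complete symmetric polynomials $\mathsf h_k(H_1,\dots,H_m)$. Therefore $\sum_L\iota_Z(L)$ is the coefficient of $\prod_aH_a^{N_a}$ in $\prod_i\mathsf h_{\nu_i}$. This is the number of non-negative integer matrices with row sums $N_a$ and column sums $\nu_i$, which is $\dim M_\nu$.

For generic $c$, Lemma 1 gives $\dim M_\nu$ distinct eigenvalues. They exhaust the $\nu$-points, and every $\iota_Z(L)$ is $1$. The equality extends to all $c$ by continuity. ∎

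Now consider a module (3.1), and write each $b^p$ as a combination of monomials for an adapted $\mu^p$. Choose one monomial for each $p$, and place its factors at distinct points near $\varepsilon_p$. Proposition 4 applies to this configuration.

Move the points to $\varepsilon_p$ one at a time. The spectrum of the module varies continuously. By Lemma 4 and Proposition 2 b), at each step the product of two cycles is replaced by the MV expansion of the product of their basis elements. In the end the spectrum of the chosen monomials is expressed through their MV expansions. Both sides are linear in each monomial, and we have proved the following.

**Theorem 5.** *Let $M$ be the module (3.1), and let $b^p=\sum_Za^p_Z\,b_Z$. For every weight $\nu\in\mathbb Z^n_{\ge0}$ with sum $\sum_p\deg b^p$, and all distinct non-zero $c_1,\dots,c_n$,*
$$\mathrm{Sp}_\nu(M)=\sum_{Z_1,\dots,Z_s}a^1_{Z_1}\cdots a^s_{Z_s}\ \mathrm{Sp}_\nu(Z_1\times\dots\times Z_s),\tag{4.4}$$
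*where $Z_p$ is placed at $\varepsilon_p$.*

**Corollary 1.** *Let $b=\sum a_Zb_Z$ be a dual canonical element of degree $N$. Let $n=N$, $\nu=(1,\dots,1)$, and let $c$ be generic. For each $\nu$-point $L\in Z$, the multiplicity of $\tau_L$ in $M(b)$ is $a_Z$. In particular $a_Z\ge0$, so there is no cancellation in (4.4).*

*Proof.* The $\nu$-points form a generic fiber of $w$. They have multiplicity one and avoid any given proper closed subset of $Z$. In particular each has top $\mu$ and lies on only one of the cycles. The eigenvalue determines $L$, because
$$\psi_L(u,z)=\chi_0(z)\,\tau_L(u,z)/\tau_L(0,z).\tag{4.5}$$
∎

The inequality $a_Z\ge0$ is also obtained in [CB].

## 5. Modules with degenerate spectrum

### 5.1. The functions $f_k$ and their cycles

Let $K=3r$ with $r\ge2$. Write $\mathbb C^K=U_1\oplus U_2\oplus U_3$, and divide $g\in U$ into $r\times r$ blocks $G_{ab}$. Put
$$\Phi=G_{13},\qquad\Phi'=G_{12}G_{22}^{-1}G_{23}-G_{13},$$
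$$\sum_{k=0}^rs^kf_k=\det(s\Phi+\Phi')=\det\begin{pmatrix}G_{12}&(1-s)G_{13}\\G_{22}&G_{23}\end{pmatrix}.$$
The last expression shows that $(1,\dots,1)$ is adapted to each $f_k$. If $y_1,\dots,y_r$ are the eigenvalues of $\Phi^{-1}\Phi'$, then $f_k=\det\Phi\cdot\mathsf e_{r-k}(y)$, where $\mathsf e$ denotes the elementary symmetric polynomials. For $r=2$ the function $f_1$ is Leclerc's imaginary vector [Le], whose square is studied in the appendix of [BKK].

Let $g',g'''$ lie in the subgroup generated by the $e_i$ with $i<2r$, and $g''$ in the subgroup generated by those with $i>r$. For $g=g'g''g'''$ one computes
$$\Phi=G'_{12}G''_{23},\qquad\Phi'=G'_{11}G'''_{12}(G''_{22}G'''_{22})^{-1}G''_{23}.\tag{5.1}$$

**Lemma 5.** *Suppose that $F=(\det\Phi)^h\varphi(y)$, with $\varphi$ a symmetric polynomial, is a non-negative combination of elements of one of the two bases. Then each element $b$ which occurs is $(\det\Phi)^h\varphi_b(y)$, where $\varphi_b$ is a symmetric polynomial with exponents in the Newton polytope of $\varphi$. If $b$ is dual canonical, $\varphi_b$ has integer coefficients.*

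*Proof.* The function $F$ is invariant under left and right multiplication by block diagonal elements of $U$. By biperfectness so is $b$.

Restrict $b$ to the matrices with $G_{aa}=1$. There it is a highest weight vector for conjugation by $GL_r^3$. Its weight is that of $(\det\Phi)^h$, so it is semi-invariant. Conjugating $G_{13}$ and $G_{23}$ to $1$ leaves an invariant polynomial of $G_{12}=1+\Phi^{-1}\Phi'$. This gives $\varphi_b$ and its integrality.

On totally non-negative matrices, $b$ lies between $0$ and a constant multiple of $F$. Choose generic totally positive elements $g',g'',g'''$ of the three subgroups, and conjugate $g'''$ by $\mathrm{diag}(s^{\omega_1},\dots,s^{\omega_r},1,\dots,1)$. By (5.1), $\Phi$ does not change, and $\Phi^{-1}\Phi'$ becomes conjugate to $\mathrm{diag}(s^{\omega_i})$ times a fixed generic matrix.

For generic $\omega_1>\dots>\omega_r$ and $s\to\infty$, the $y_i$ are thus asymptotic to non-zero multiples of $s^{\omega_i}$. So the $\omega$-degree of $\varphi_b$ is at most that of $\varphi$. By symmetry and continuity this holds for all $\omega$. ∎

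For a polynomial matrix $\mathsf P(t)$ write $L[\mathsf P]=O^K\mathsf P^{-1}$. The monic $\mathsf P$ of a given degree form an open chart in the variety of lattices. These are the Mirković–Vybornov coordinates, used for computing fusions in [BDK]. Put
$$X(A,B,C)=\begin{pmatrix}0&A&C\\0&0&B\\0&0&0\end{pmatrix}.$$
For $0\le j\le r$, let $Z_j$ be the closure of the set of lattices $L[t-X(A,B,C)]$ such that
$$AB=0,\quad\operatorname{rk}A=j,\quad\operatorname{rk}B=r-j,\quad C(\ker B)\subset\operatorname{im}A.\tag{5.2}$$
It is irreducible of dimension $2r^2$.

**Proposition 6.** *$Z_j$ is an MV cycle and $b_{Z_j}=f_j$. The functions $f_j$ and $f_0f_r$ belong to both bases.*

*Proof.* Replace the middle diagonal block of $X$ by $\varepsilon\ne0$ and impose $AB=\varepsilon C$. Then $X/\varepsilon$ is a projector. The parts of $L[t-X]$ at $0$ and at $\varepsilon$ are given by the row spaces of $\varepsilon-X$ and of $X$. The first is $U_3$ plus a general $r$-plane in $U_1\oplus U_2$. The second is a general $r$-plane in $U_2\oplus U_3$. These two Grassmannians are the cycles of $\det G_{12}$ and $\det G_{23}$, and
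$$\det G_{12}\det G_{23}=\sum_kf_k.$$

A triple (5.2) has $C=A_1B+AB_1$ for some $A_1,B_1$. It is the limit of the triples $(A+\varepsilon A_1,\,B+\varepsilon B_1,\,C+\varepsilon A_1B_1)$, which lie in the family. So $Z_j$ is a component of the fusion, with top $(1,\dots,1)$. By Lemma 5, $b_{Z_j}$ is a combination of the $f_k$.

The dual of $L/O^K$ is a quotient of the module of columns $O^K$. For $L[t-X]$ it is $\mathbb C^K$, with $t$ acting as $X$. Under (5.2), the submodule generated by $U_2$ has dimension at most $r+j$, and the one generated by $U_1\oplus U_3$ has dimension at most $3r-j$. These are closed conditions. So every torus-fixed point $\lambda$ of $Z_j$ satisfies
$$j-r\le\theta\le j,\qquad\text{where }\theta=\lambda_{r+1}+\dots+\lambda_{2r}-r.$$

For a prefix of a word, as in Proposition 2 c), $\theta$ is the number of letters $r$ minus the number of letters $2r$. By (5.1), $f_k(g'g''g''')$ is non-zero and has degrees $k,r,r-k$ in $G'_{12},G''_{23},G'''_{12}$. If $f_k$ occurs in $b_{Z_j}$, some word of $b_{Z_j}$ therefore has prefixes with $\theta=k$ and $\theta=k-r$. This forces $k=j$.

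Thus $f_j$ is a positive integer multiple of $b_{Z_j}$. By Lemma 2 the latter is dual canonical, and the integrality in Lemma 5 shows that the multiple is $1$.

Finally, $f_0f_r$ spans the lowest weight space of $V_\lambda$, where $\lambda$ is the sum of the $r$-th and $2r$-th fundamental weights. It is a positive integer multiple of a common basis element, and again the multiple is $1$. ∎

### 5.2. The fusion

Let $Z_*$ be the closure of the set of lattices $L[t^2-pt+p']$ with $p=X(\alpha,\beta,\gamma)$ and $p'=X(0,0,\gamma')$. It has dimension $4r^2$. Put $\Gamma=\alpha^{-1}\gamma\beta^{-1}$ and $\Gamma'=\alpha^{-1}\gamma'\beta^{-1}$.

**Proposition 7.** *Near a generic point of $Z_*$, the fusion family of $Z_j$ and $Z_{r-j}$ is the union of $\binom rj$ smooth sheets. They consist of the lattices $L[t^2-(\varepsilon+p)t+p']$ with*
$$p=X(\alpha,\beta,\gamma),\qquad p'=X(\varepsilon\alpha\pi,\ \varepsilon(1-\pi)\beta,\ \gamma').\tag{5.3}$$
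*On each sheet $\pi$ is holomorphic in $\alpha,\beta,\gamma,\gamma',\varepsilon$. At $\varepsilon=0$ it runs over the spectral projectors of $\Gamma'$ of rank $j$.*

*Consequently $b_{Z_*}=f_0f_r$, and its coefficient in the MV expansion of $f_jf_{r-j}$ is $\binom rj$.*

*Proof.* Let $X=X(A,B,C)$ and $X'=X(A',B',C')$ satisfy (5.2) for $j$ and for $r-j$. Then $X^2=X'^2=0$, and all triple products vanish. Therefore
$$(t-X)\bigl(t-\varepsilon-X'-\varepsilon^{-1}[X,X']\bigr)=(t-\varepsilon-X')\bigl(t-X-\varepsilon^{-1}[X,X']\bigr).$$
This matrix defines the sum of $L[t-X]$ and $L[t-\varepsilon-X']$. It equals $t^2-(\varepsilon+p)t+p'$ with $p=X(\alpha,\beta,\gamma)$ and $p'=X(\varepsilon A,\varepsilon B,\gamma')$, where
$$\alpha=A+A',\quad\beta=B+B',\quad\gamma=C+C'+\varepsilon^{-1}(AB'-A'B),\quad\gamma'=\varepsilon C+AB'.$$

Suppose that $\alpha$ and $\beta$ are invertible. The rank conditions show that $\pi=\alpha^{-1}A$ is a projector of rank $j$. The equations $AB=A'B'=0$ give $B=(1-\pi)\beta$ and $B'=\pi\beta$. Hence
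$$\varepsilon C=\gamma'-\alpha\pi\beta,\qquad\varepsilon C'=\varepsilon\gamma-\gamma'+\alpha(1-\pi)\beta.$$
The last condition of (5.2), for $X$ and for $X'$, now says that $\operatorname{im}\pi$ is $\Gamma'$-invariant and that $\ker\pi$ is $(\Gamma'-\varepsilon\Gamma)$-invariant. Conversely, every such projector gives a pair $X,X'$.

Near a generic point of $Z_*$ both matrices have distinct eigenvalues. So $\operatorname{im}\pi$ and $\ker\pi$ correspond to subsets of $\{1,\dots,r\}$ of sizes $j$ and $r-j$.

- If the subsets are complementary, $\pi$ is holomorphic and we obtain a sheet (5.3).
- If they meet, the two subspaces contain unit vectors at distance $O(\varepsilon)$. Then $\varepsilon\pi$ is bounded away from $0$, and these lattices stay away from the given point.

This proves the first claim. Since $\varepsilon$ is a coordinate on each sheet, $Z_*$ has multiplicity $\binom rj$ in the fusion. For $j=0$ the product $f_0f_r$ is a single basis element, so it is $b_{Z_*}$. ∎

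### 5.3. The composition factors

The next lemma is proved in [KKKO] for quantum affine algebras. We repeat their argument for the Yangian.

**Lemma 6.** *Let $M_1,M_2$ be irreducible $Y(\mathfrak{sl}_n)$-modules, and let $W$ be an evaluation module with rectangular highest weight. Then $\mathrm{Hom}(M_1\otimes M_2,W)$ and $\mathrm{Hom}(W,M_1\otimes M_2)$ have dimension at most $1$.*

*Proof.* The duals of $W$ are again rectangular evaluation modules. By duality it is therefore enough to show that $M'\otimes W$ has a simple socle for every irreducible $M'$.

The universal $R$-matrix gives intertwiners $W(s)\otimes M\to M\otimes W(s)$ which are natural and multiplicative in $M$. For irreducible $M$ they are rational in $s$ up to a scalar series [D1]. Let $\rho\ne0$ be the leading Laurent coefficient at $s=0$ for $M=M'$. For $M=W$ the leading coefficient is a scalar, since $W\otimes W$ is irreducible [M, Ch. 6].

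For any submodule $S\ne0$ of $M'\otimes W$ we thus have $(\rho\otimes1)(W\otimes S)\subset S\otimes W$. The contractions of $S$ with functionals on $W$ span a non-zero submodule of $M'$, hence all of $M'$. It follows that $\operatorname{im}\rho\subset S$. ∎

**Proposition 8.** *We have $f_1f_{r-1}=d+a\,f_0f_r$, where $d$ is a dual canonical element and $0\le a\le4$.*

*Proof.* The integer points of the Newton polytope of $\mathsf e_1\mathsf e_{r-1}$ are $(1,\dots,1)$ and the permutations of $(2,1,\dots,1,0)$. By Lemma 5, the dual canonical elements occurring in $f_1f_{r-1}$ lie in a two-dimensional space which contains $f_0f_r$. So exactly one other element $d$ occurs. The monomial $y_1^2y_2\cdots y_{r-1}$ has coefficient $1$ in $\mathsf e_1\mathsf e_{r-1}$. By integrality $d$ occurs once.

The number $a$ does not depend on $n$, and we bound it by taking $n=2r$. We may assume $a>0$. By Proposition 3, $M(f_0)$ is one-dimensional, and $W=M(f_r)$ is an evaluation module of highest weight $((2r)^r)$.

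Restrict $M=M(f_1)\otimes M(f_{r-1})$ to $Y(\mathfrak{sl}_n)$. Its composition series has $a$ factors $W$ and at most one further factor $M(d)$. Cutting the series at that factor gives a submodule and a quotient of total length $a$, all of whose factors are $W$. Let $E$ be either of them, and let $k$ be its length. We show that $k\le2$.

As an $\mathfrak{sl}_n$-module, $E=W\otimes\mathbb C^k$. The adjoint representation occurs only once in $\mathrm{End}\,W$. So the second set of generators of $Y(\mathfrak{sl}_n)$ acts as the first set tensored with a fixed matrix. In other words, $E$ is the restriction of the module
$$t_{ij}(z)\mapsto\delta_{ij}+E_{ij}\otimes(z-J)^{-1}$$
for a $k\times k$ matrix $J$ with one eigenvalue. By Lemma 6, $J$ is a single Jordan block.

Let $\mathsf T(z)$ be the matrix with $(i,j)$ entry $t_{ji}(z)$. The coefficients of $\Pi(z)=\mathsf T(z)_{12}\,(\mathsf T(z)^{-1})_{21}$ lie in $Y(\mathfrak{sl}_n)$. On $W$ the matrix $\mathsf E=(E_{ji})$ satisfies $(\mathsf E-2r)(\mathsf E+r)=0$, since $2r$ and $-r$ are the contents of the boxes that can be added to the rectangle. So on $E$
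$$\Pi(z)=-E_{21}E_{12}\otimes\bigl((z-J+2r)(z-J-r)\bigr)^{-1}.$$
It has two poles of order $k$, at distance $3r$ from each other.

Each $f_j$ has the weight of $\prod_{i\le r}g_{i,i+2r}$. Hence $M$ is a subquotient of a product $\bigotimes_lV(z_l)$ with $z_l\in\{2,\dots,3r\}$, in which $2$ and $3r$ each occur twice. On $V(z_l)$ we have $\mathsf T=1+P/(z-z_l)$, where $P$ is the flip. It follows that
$$\Pi(z)\prod_l\bigl((z-z_l)^2-1\bigr)$$
is a polynomial on $M$. The two poles must therefore be $1$ and $3r+1$, where this product has double zeros. So $k\le2$ and $a\le4$. ∎

### 5.4. The eigenspaces

**Proposition 9.** *Let $n=4r^2$, $\nu=(1,\dots,1)$, and let $c$ be generic. Let $L_0$ be a $\nu$-point of $Z_*$, and let $\mathfrak m$ be the maximal ideal of the Bethe algebra defined by $\tau_{L_0}$. Then $\mathfrak m^2$ kills the corresponding generalized eigenspace of $M(f_1)\otimes M(f_{r-1})$.*

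*Proof.* By Corollary 1 and Proposition 7, this space has dimension $r$. The point $L_0$ is generic in $Z_*$, and $w$ is étale there. So each of the $r$ sheets (5.3) for $j=1$ contains a holomorphic curve $L_k(\varepsilon)$ of $\nu$-points through $L_0$. By Theorem 5, the $\tau_k(\varepsilon)=\tau_{L_k(\varepsilon)}$ are eigenvalues on $M(f_1)\otimes M(f_{r-1})(\varepsilon)$.

We claim that the derivatives $\tau_k'(0)$ are affinely independent. Suppose that $\sum\lambda_k=0$ and $\sum\lambda_k\tau_k'(0)=0$. Then $\zeta=\sum\lambda_kL_k'(0)$ is a tangent vector to the space of pairs $(p,p')$ at $\varepsilon=0$. By (4.5), in which $\chi_0$ depends only on $\varepsilon$, the derivative of $\psi_L$ along $\zeta$ is zero.

Differentiating $\psi_L(u,\partial)h=0$ shows that the derivative along $\zeta$ of any section $h$ of $\mathcal H$ lies in $H_{L_0}$. The entries of $p,p'$ are among the Grassmannian coordinates of $L/O^K$, so $\zeta=0$. By (5.3) this gives $\sum\lambda_k\pi_k=0$, where the $\pi_k$ are the rank one spectral projectors of $\Gamma'$. Hence all $\lambda_k$ vanish.

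For small $\varepsilon\ne0$ the $\tau_k(\varepsilon)$ are therefore distinct. They are simple, and they are all the eigenvalues near $\tau_{L_0}$. The spectral projector onto this group of eigenvalues defines a free module $\mathcal F$ of rank $r$ over the ring $\mathbb C\{\varepsilon\}$ of convergent series. The Bethe algebra acts on $\mathcal F$ through the $\mathbb C\{\varepsilon\}$-subalgebra $\mathcal R\subset\mathbb C\{\varepsilon\}^r$ generated by its tuples of eigenvalues.

By the claim, $\varepsilon$ and the image of $\mathfrak m$ span $\varepsilon\mathbb C\{\varepsilon\}^r$ modulo $\varepsilon^2$. Nakayama's lemma gives $\varepsilon\mathbb C\{\varepsilon\}^r\subset\mathcal R$. So the image of $\mathfrak m^2$ lies in $\varepsilon^2\mathbb C\{\varepsilon\}^r\subset\varepsilon\mathcal R$, and it kills $\mathcal F/\varepsilon\mathcal F$. ∎

By Propositions 7 and 8, the coefficient of $b_{Z_*}=f_0f_r$ in the MV expansion of $d$ is $r-a\ge r-4$. The other coefficients are non-negative. By Theorem 5, $\mathrm{Sp}_\nu(M(d))$ therefore contains $r-4$ copies of $\mathrm{Sp}_\nu(M(f_0f_r))$. The module $M(f_0f_r)$ is non-zero for $n\ge2r$.

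In the setting of Proposition 9, let $\mathcal E$ be the generalized eigenspace of $\tau_{L_0}$ in $M(d)$. It has dimension $r-a$, and $\mathfrak m^2\mathcal E=0$. The anti-automorphism $t_{ij}\mapsto t_{ji}$ fixes every $t^I_I$. So the Bethe algebra is self-adjoint for the non-degenerate contravariant form of the irreducible module $M(d)$.

The eigenspace of $\tau_{L_0}$ is therefore the orthogonal complement of $\mathfrak m\mathcal E$ in $\mathcal E$. It also contains $\mathfrak m\mathcal E$, so its dimension is at least $(r-a)/2$. A limit of joint eigenspaces in a Grassmannian is contained in a joint eigenspace, so this bound passes from generic $c$ to all $c$. Finally, self-adjointness shows that a cyclic vector would force all joint eigenspaces to be lines. We arrive at the following.

**Theorem 10.** *Let $r\ge6$, and let $d$ be the dual canonical element of Proposition 8.*

a) *For $n\ge2r$, the $Y(\mathfrak{gl}_n)$-module $M(d)$ is irreducible. For every twist, the transfer matrices have on it a joint eigenvalue of multiplicity at least $r-4$.*

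b) *For $n=4r^2$ and every twist, they have a joint eigenspace in $M(d)$ of dimension at least $(r-4)/2$. If $r\ge7$, the Bethe algebra has no cyclic vector in $M(d)$, and this chain is not perfectly integrable.*
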